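\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#1 \thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\pos}{pos}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
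\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}

\title{A Horn Theorem for Products of Grothendieck Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which symmetric Grothendieck polynomials occur in a product of others. The answer is an eigenvalue problem for Hermitian matrices, and it extends the theorem of Klyachko and Knutson--Tao from the cohomology of Grassmannians to their K-theory. In particular, the vanishing of K-theoretic Littlewood--Richardson coefficients is decidable in polynomial time. The main step is to show that a Grassmannian of subrepresentations of a general quiver representation is either uniruled or has positive geometric genus.
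\end{abstract}

\maketitle

\section{Introduction}

The Grothendieck polynomials $\mathfrak G_w$ of Lascoux and Sch\"utzenberger \cite{LS} represent the structure sheaves of Schubert varieties. They are inhomogeneous, and a recurring difficulty is to say how far above the lowest degree their terms reach. For the expansion in monomials, M\'esz\'aros, Setiabrata and St.~Dizier derived an upper bound from their orthodontia formula \cite{MSS1}, and they later made detailed conjectures about the support \cite{MSS2}, refining one of Monical, Tokcan and Yong \cite{MTY}. The conjectured saturation and interval properties were recently proved by Nguyen-Dang and Wang \cite{NDW}; see \cite{CR} for double Grothendieck polynomials.

Here we study the support problem that belongs to Schubert calculus itself, in which a product is expanded in the Grothendieck basis. Let $G_\lambda$ be the symmetric Grothendieck function of a partition $\lambda$, the stable limit of $\mathfrak G_w$ for a Grassmannian permutation $w$. The coefficients in
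\[ G_\lambda G_\mu=\sum_\nu c_{\lambda\mu}^{\nu}G_\nu \]
are the structure constants of the K-theory of Grassmannians. Buch \cite{Buch} gave a tableau rule for them. When is $c_{\lambda\mu}^\nu\ne0$?

If $|\nu|=|\lambda|+|\mu|$, then $c_{\lambda\mu}^\nu$ is a Littlewood--Richardson coefficient. By Klyachko \cite{Kly} and Knutson--Tao \cite{KT}, it is nonzero exactly when $\lambda,\mu,\nu$ are the spectra of Hermitian matrices $A,B,A+B$. This settled Horn's conjecture and gave a polynomial time test \cite{DLM,MNS}. There are versions in quantum cohomology \cite{Bel} and in equivariant cohomology \cite{ARY1,ARY2}. To our knowledge there has been none in K-theory; see the survey \cite{RYY}. One obstacle is that the nonzero triples are not the lattice points of a cone: $c_{(1),(1)}^{(2,1)}=-1$, while $c_{(2),(2)}^{(4,2)}=0$.

Our main theorem answers the question, for any number of factors. For a Hermitian matrix $X$ and a real number $s$, we write $X\succeq s$ if every eigenvalue of $X$ is at least $s$, and we use $X\preceq s$ likewise.

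\begin{theorem}\label{thm:main}
Let $\lambda^1,\dots,\lambda^{r-1}$ and $\nu$ be partitions inside a rectangle with $n\geq1$ rows and $q\geq1$ columns, and put $\lambda^r=(q-\nu_n,\dots,q-\nu_1)$. Then $G_\nu$ has nonzero coefficient in $G_{\lambda^1}\cdots G_{\lambda^{r-1}}$ if and only if both of the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $n\times n$ Hermitian matrices $A_1,\dots,A_r$ with spectra $\lambda^1,\dots,\lambda^r$ and $A_1+\dots+A_r\preceq q$.
\item There are $n\times n$ Hermitian matrices $X_k$ with eigenvalues $x^k_1\ge\dots\ge x^k_n$, and $q\times q$ Hermitian matrices $Y_k$ with eigenvalues $y^k_1\ge\dots\ge y^k_q$, for $1\le k\le r$, such that
\[ X_1+\dots+X_r\succeq n+q-1,\qquad Y_1+\dots+Y_r\succeq0, \]
and $x^k_a+y^k_b\le a+b-2$ for every $k$ and every box $(a,b)$ of the rectangle outside $\lambda^k$.
\end{enumerate}
\end{theorem}

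Condition (i) is classical. It says that the cohomology classes of $\lambda^1,\dots,\lambda^r$ have nonzero product, and it bounds $\nu$ from below. Condition (ii) is new and bounds $\nu$ from above.

Let $\lambda^{[t]}$ denote the partition obtained from $\lambda$ by replacing each box with a $t\times t$ square.

\begin{corollary}\label{cor:main}
In the setting of Theorem \ref{thm:main}, let $F=G_{\lambda^1}\cdots G_{\lambda^{r-1}}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Whether $G_\nu$ occurs in $F$ can be decided in deterministic time polynomial in $n$, $q$ and $r$.
\item If $\nu'\subseteq\nu\subseteq\nu''$ and both $G_{\nu'}$ and $G_{\nu''}$ occur in $F$, then so does $G_\nu$.
\item If $G_{\nu^{[t]}}$ occurs in $G_{(\lambda^1)^{[t]}}\cdots G_{(\lambda^{r-1})^{[t]}}$ for some $t\ge1$, then $G_\nu$ occurs in $F$.
\end{enumerate}
\end{corollary}

Part (b) is the counterpart of the interval property of \cite{MSS2}, and part (c) is a saturation theorem. Saturation for the usual stretching is false: Example \ref{ex:stretch} gives a triple with $c_{2\lambda,2\mu}^{2\nu}\neq0$ and $c_{\lambda\mu}^\nu=0$.

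We deduce Theorem \ref{thm:main} from a result in birational geometry. The notation is explained in Section \ref{sec:background}.

\begin{theorem}\label{thm:quiver}
Let $M$ be a general representation of dimension $\beta+\gamma$ of an acyclic quiver, and assume that $Z=\Gr_\beta(M)$ is nonempty. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $H^0(Z,\omega_Z)\ne0$.
\item Some point of $Z$ lies on no rational curve.
\item $\eu\delta\gamma+\eu\beta\delta\le0$ for all $\delta\in\Quot(\beta)\cap\Sub(\gamma)$.
\end{enumerate}
\end{theorem}

That K-theoretic structure constants count differential forms is due to Brion \cite{Brion}. The use of quivers for Horn's problem comes from \cite{DW,CBG}, and the case $\dim Z=0$ was related to Schubert calculus in \cite{DSW}. We rely throughout on Schofield's work \cite{Sch1,Sch2}. Condition (c) readily gives a section of some power of $\omega_Z$, and the difficulty is to reach the first power. We do this by moving toward $\omega_Z$ through cones attached to perpendicular categories, each of which has integral coordinates. The procedure is modeled on the minimal model program with scaling \cite{BCHM} and on complementary pivoting \cite{Lemke}, though it uses no results from either.

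\subsection*{Outline of this paper}
Section \ref{sec:background} states the results we quote. Section \ref{sec:forms} constructs sections of line bundles and rational curves on quiver Grassmannians. Section \ref{sec:charts} introduces the cones and shows how to cross their walls, and Section \ref{sec:nonvanishing} proves Theorem \ref{thm:quiver}. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:application}. Section \ref{sec:flags} discusses arbitrary permutations.

\section{Background}\label{sec:background}

\subsection{Conventions}
We work over $\C$ and write $[m]=\{1,\dots,m\}$. The word \emph{general} means outside a countable union of proper closed subsets. The box $(a,b)$ lies in row $a$ and column $b$, so it is outside $\lambda$ when $b>\lambda_a$.

\subsection{K-Theory of Grassmannians}
Put $m=n+q$. For $\lambda$ inside the $n\times q$ rectangle, let $\cO_\lambda$ be the class of the structure sheaf of the Schubert variety of codimension $|\lambda|$ in $\Gr(n,m)$, and let $\lambda^\vee=(q-\lambda_n,\dots,q-\lambda_1)$.

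\begin{theorem}[{\cite[Section 8]{Buch}}]\label{thm:buch}
Sending $G_\lambda$ to $\cO_\lambda$ if $\lambda$ fits in the rectangle, and to $0$ otherwise, defines a ring homomorphism. Moreover $\chi(\cO_\lambda\cdot\cO_{\nu^\vee}\cdot[\cO(-1)])$ equals $1$ if $\lambda=\nu$ and $0$ otherwise.
\end{theorem}

\subsection{Quiver Representations}
Let $\Gamma$ be a finite quiver without oriented cycles, with vertex set $\Gamma_0$. Representations are finite dimensional. The \emph{Euler form} on $\R^{\Gamma_0}$ is
\[ \eu\delta\epsilon=\sum_v\delta_v\epsilon_v-\sum_{u\to v}\delta_u\epsilon_v. \]
It is unimodular. Inside a linear or bilinear form, a representation stands for its dimension vector. Thus $\eu L{L'}=\dim\Hom(L,L')-\dim\Ext^1(L,L')$. Since $\Ext^2=0$, the vanishing of $\Ext^1(L,L')$ passes to subrepresentations of $L$ and to quotients of $L'$, and subobjects of projectives are projective.

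The \emph{quiver Grassmannian} $\Gr_\beta(M)$ is the projective scheme of subrepresentations of $M$ of dimension $\beta$. Let $\Quot(\beta)$ and $\Sub(\beta)$ be the convex cones spanned by the dimension vectors of the quotients, respectively the subrepresentations, of a general representation of dimension $\beta$. By properness, every representation of dimension $\beta$ has quotients and subrepresentations with each of these dimension vectors.

\begin{theorem}[{\cite[Theorems 3.3 and 5.4]{Sch2}}]\label{thm:schofield}
Let $\beta,\gamma$ be dimension vectors.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A general pair $(L,L')$ of dimensions $(\beta,\gamma)$ has $\Hom(L,L')=0$ if and only if $\eu\cdot\gamma\le0$ on $\Quot(\beta)$.
\item A general $M$ of dimension $\beta+\gamma$ has $\Gr_\beta(M)\neq\emptyset$ if and only if $\eu\cdot\gamma\ge0$ on $\Sub(\beta)$.
\end{enumerate}
\end{theorem}

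By \emph{duality} we mean passing to dual vector spaces and the opposite quiver. It exchanges subrepresentations with quotients, projectives with injectives, and the two arguments of the Euler form.

\subsection{Perpendicular Categories}
Let $\cS$ be a full subcategory. A \emph{reflection} of $L$ into $\cS$ is a map $L\to L_\cS$ with $L_\cS\in\cS$ through which every map from $L$ to an object of $\cS$ factors uniquely.

\begin{lemma}\label{lem:reflection}
Suppose that $\cS$ is closed under extensions, $L\to L_\cS$ is a reflection, and $E\in\cS$. Then $\Ext^1(L_\cS,E)\to\Ext^1(L,E)$ is injective. Hence $\eu LE\le\eu{L_\cS}E$.
\end{lemma}
\begin{proof}
If the pullback of $0\to E\to E'\to L_\cS\to0$ to $L$ splits, then $L\to L_\cS$ lifts to $E'\in\cS$. The lift factors through $L_\cS$, and by uniqueness this splits the sequence. The inequality follows because $\Hom(L,E)=\Hom(L_\cS,E)$.
\end{proof}

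Write $L\perp L'$ if $\Hom(L,L')=\Ext^1(L,L')=0$, and define ${}^\perp\cU$ and $\cU^\perp$ accordingly. A representation $E$ is \emph{exceptional} if $\End(E)=\C$ and $\Ext^1(E,E)=0$. Its orbit is then open, so $E$ is determined by its dimension vector. Call a subcategory \emph{admissible} if it is generated, under kernels, cokernels and extensions, by a possibly empty sequence of exceptional representations with $E_j\perp E_i$ for $i<j$. Let $K_0(\cU)$ and $\cone(\cU)$ be the group and the cone spanned by the dimension vectors of objects of $\cU$.

\begin{theorem}[\cite{GL,Sch1,CB,KS}]\label{thm:perp}
Let $\cU$ be admissible and $\cW={}^\perp\cU$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\cU$ is equivalent to the category of representations of an acyclic quiver, and its simple objects give a basis of $K_0(\cU)$.
\item $\cW$ and $\cU^\perp$ are admissible, $\cW^\perp=\cU={}^\perp(\cU^\perp)$, and $\Z^{\Gamma_0}=K_0(\cW)\oplus K_0(\cU)$.
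\item Every $L$ has a reflection $L\to L_\cU$. Its cokernel lies in $\cW$, and its kernel is a quotient of an object of $\cW$.
\end{enumerate}
\end{theorem}

The cokernel in (c) is an injective object of $\cW$, because it is a quotient of $L_\cU$ and $\Ext^1(\cW,L_\cU)=0$.

\subsection{Sums of Hermitian Matrices}
Fix general complete flags $F^1,\dots,F^r$ in $\C^n$. For a subspace $T$, let $\pos_k(T)=\{a\in[n]\mid T\cap F^k_a\ne T\cap F^k_{a-1}\}$. The tuples $(\pos_1(T),\dots,\pos_r(T))$ that occur are exactly those whose Schubert classes have nonzero product.

\begin{theorem}[Friedland \cite{Fri}, Fulton \cite{Ful}]\label{thm:ff}
Let $x^1,\dots,x^r\in\R^n$ be weakly decreasing and let $s\in\R$. There are Hermitian matrices $X_k$ with spectra $x^k$ and $\sum X_k\preceq s$ if and only if
\begin{equation}\label{eq:ffsub}
\sum_k\sum_{a\in\pos_k(T)}x^k_a\le s\dim T\quad\text{for all }T\subseteq\C^n.
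\end{equation}
\end{theorem}

Applying this to $-X_k$ and the dual flags shows that $\sum X_k\succeq s$ is attainable if and only if
\begin{equation}\label{eq:ffquot}
\sum_k\sum_{a\notin\pos_k(T)}x^k_a\ge s(n-\dim T)\quad\text{for all }T\subseteq\C^n.
\end{equation}

\section{Sections and Rational Curves on Quiver Grassmannians}\label{sec:forms}

This section gives the two geometric constructions behind Theorem \ref{thm:quiver}. Until the end of Section \ref{sec:nonvanishing}, $M$ is general of dimension $\beta+\gamma$, the scheme $Z=\Gr_\beta(M)$ is nonempty, and
\[ \theta=\eu\cdot\gamma+\eu\beta\cdot . \]
A \emph{weight} is a linear form $\sigma(\delta)=\sum_v\sigma_v\delta_v$ on $\R^{\Gamma_0}$. The weight $\theta$ is unchanged by duality, and
\begin{equation}\label{eq:theta}
\theta_v=\beta_v+\gamma_v-\sum_{v\to u}\gamma_u-\sum_{u\to v}\beta_u.
\end{equation}

Let $\cN_v$ and $\cQ_v$ be the tautological subbundle and quotient bundle on $\Gr(\beta_v,M_v)$. Inside the product of these Grassmannians, $Z$ is the zero scheme of a general section of the globally generated bundle $\bigoplus_{u\to v}\cN_u^*\otimes\cQ_v$. So $Z$ is smooth of pure dimension $\eu\beta\gamma$. For an integral weight $\sigma$, put
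\[ \cL(\sigma)=\bigotimes_v(\det\cN_v)^{\sigma_v}\cong\bigotimes_v(\det\cQ_v)^{-\sigma_v}. \]
The adjunction formula and \eqref{eq:theta} give $\omega_Z\cong\cL(\theta)$.

\begin{definition}
A \emph{splitting} of a weight $\sigma$ is an expression $\sigma=\sigma'+\sigma''$ with $\sigma'\le0$ on $\Quot(\beta)$ and $\sigma''\le0$ on $\Sub(\gamma)$. It is \emph{integral} if $\sigma'$ and $\sigma''$ are.
\end{definition}

By duality of polyhedral cones, $\sigma$ has a splitting if and only if $\sigma\le0$ on $\Quot(\beta)\cap\Sub(\gamma)$. If $\sigma$ is rational, the splitting can be taken rational.

\begin{proposition}\label{prop:sections}
If $\sigma$ has an integral splitting, then $H^0(Z,\cL(\sigma))\ne0$.
\end{proposition}
\begin{proof}
The variety of all pairs $N\subseteq M$ of the given dimensions is irreducible and dominates the space of all $M$. Hence $Z$ has a point $N$ for which $N$ and $M/N$ are general. We find a section of $\cL(\sigma')$ that is nonzero at this point. Duality gives one of $\cL(\sigma'')$, and their product is the required section.

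Starting from the sinks, define $\kappa_v=\max(0,\sigma'_v+\sum_{v\to u}\kappa_u)$. Then $\sigma'=\eu\cdot\kappa-\pi$, where $\pi_v\ge0$ for all $v$, and $\pi_v=0$ on the support $S$ of $\kappa$. Let $L$ be a quotient of $N$, and let $L_S$ be its largest quotient supported on $S$. By Lemma \ref{lem:reflection},
\[ \eu L\kappa\le\eu{L_S}\kappa=\sigma'(L_S)\le0. \]
Theorem \ref{thm:schofield}(a) provides $K$ of dimension $\kappa$ with $\Hom(N,K)=0$. This says that the natural map
\[ \bigoplus_v\cN_v^*\otimes K_v\longrightarrow\bigoplus_{u\to v}\cN_u^*\otimes K_v \]
is injective at the point $N$. Its target is globally generated, so we can add a trivial summand to its source and make it bijective at $N$. The determinant is a section of $\cL(\eu\cdot\kappa)$ that is nonzero at $N$. Finally, $\cL(-\pi)$ is globally generated.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $N\in Z$ and $Q=M/N$. Let $E$ satisfy $\End(E)=\C$ and $\Hom(E,Q)\ne0$. Suppose that there is a map $p\colon N\to E$ with $ip\ne0$ for every nonzero $i\colon E\to Q$. If
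\[ \Ext^1(E,E)=0\quad\text{or}\quad\eu EE+\eu E\gamma\ge1, \]
then $N$ lies on a rational curve in $Z$.
\end{lemma}
\begin{proof}
Push out $0\to N\to M\to Q\to0$ along $p$. We obtain an exact sequence $0\to E\xrightarrow{j}M'\to Q\to0$ and a map $f\colon M\to M'$ that restricts to $jp$ on $N$. Let $H$ be the scheme of pairs $(E',j')$, where $E'$ is a representation on the vector spaces of $E$ and $j'\colon E'\to M'$ is a homomorphism. Near $(E,j)$, the map $j'$ is injective and $M\to M'/j'(E')$ is surjective. Thus
\[ \phi(E',j')=f^{-1}(j'(E')) \]
defines a morphism from a neighborhood of $(E,j)$ to $Z$, with $\phi(E,j)=N$. Its differential sends a tangent vector $(\dot E,h)$ to $ip\in\Hom(N,Q)$, where $i$ is the composite of $h$ with $M'\to Q$.

Suppose that there is $h\in\Hom(E,M')$ not proportional to $j$. Then $i\ne0$, since $\End(E)=\C$. So $\phi$ is nonconstant on the line $(E,j+sh)$, and we are done.

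Otherwise $\dim\Hom(E,M')=1$. No nonzero map $E\to Q$ lifts to $M'$, so $\Ext^1(E,E)\ne0$. The hypothesis now reads $\eu E{M'}\ge1$, which forces $\Ext^1(E,M')=0$. Hence $H$ is a vector bundle over a neighborhood of $E$ in the space of representations, and $(E,j)$ has a neighborhood in $H$ isomorphic to an open subset of an affine space. Take $0\ne i\in\Hom(E,Q)$ and lift it to linear maps $h_v\colon E_v\to M'_v$. For each arrow $e\colon u\to v$, the map $M'_eh_u-h_vE_e$ takes values in $j(E_v)$, so it equals $j\dot E_e$ for some $\dot E_e$. Then $(\dot E,h)$ is tangent to $H$, with image $ip\ne0$. So $\phi$ is nonconstant on some line through $(E,j)$ in that affine space.
\end{proof}

\section{Charts and Wall Crossing}\label{sec:charts}

Fix any point $N\in Z$ and put $Q=M/N$. We construct cones in which every integral weight has an integral splitting. We then show that a ray heading for $\theta$ can always pass from one cone to another, unless $N$ lies on a rational curve.

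For $S\subseteq\Gamma_0$, let $\cR_S$ be the category of representations supported on $S$.

\begin{definition}
A \emph{chart} is a triple $(S,\cW,\cU)$, where $\cU$ is an admissible subcategory of $\cR_S$ and $\cW={}^\perp\cU\cap\cR_S$.
\end{definition}

Given a chart, each weight can be written uniquely as
\begin{equation}\label{eq:coordinates}
\sigma=\eu\cdot\kappa+\eu\eta\cdot-\pi,
\end{equation}
with $\kappa\in K_0(\cU)\otimes\R$, with $\eta\in K_0(\cW)\otimes\R$, and with $\pi_v=0$ for $v\in S$. Indeed, \eqref{eq:coordinates} says that $\sigma=\eu\cdot\kappa$ on $\cU$ and $\sigma=\eu\eta\cdot$ on $\cW$. These equations determine $\kappa$ and $\eta$, and then $\pi$. By Theorem \ref{thm:perp}(a), the Euler form is unimodular on $K_0(\cU)$ and on $K_0(\cW)$. So \emph{$\kappa$, $\eta$ and $\pi$ are integral whenever $\sigma$ is}.

\begin{definition}
The \emph{cell} of a chart is the set of weights \eqref{eq:coordinates} such that
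\begin{itemize}
\item $\kappa\in\cone(\cU)$, and $\eu L\kappa\le0$ for every quotient $L$ of $N$;
\item $\eta\in\cone(\cW)$, and $\eu\eta L\le0$ for every subrepresentation $L$ of $Q$;
\item $\pi_v\ge0$ for all $v$.
\end{itemize}
It is a rational polyhedral cone. The chart is \emph{full} if its cell has nonempty interior.
\end{definition}

An integral weight in a cell has the integral splitting $\sigma'=\eu\cdot\kappa-\pi$, $\sigma''=\eu\eta\cdot$. Duality exchanges $(N,\cU,\kappa)$ with $(Q,\cW,\eta)$ and preserves cells.

\begin{example}\label{ex:start}
The chart $(\emptyset,0,0)$ is full. Its cell is the orthant of weights with all $\sigma_v\le0$.
\end{example}

To describe a cell by inequalities we need two more objects. First, $N$ has a reflection $N_\cU$, obtained by applying Theorem \ref{thm:perp}(c) to the largest quotient of $N$ in $\cR_S$. The cokernel of $N\to N_\cU$ is an injective object of $\cW$. Dually, there is a universal map $Q^\cW\to Q$ from an object of $\cW$.

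Second, let $v\notin S$. By Theorem \ref{thm:perp}, the category $\cW^\perp\cap{}^\perp\cU\cap\cR_{S\cup\{v\}}$ is generated by one exceptional representation $E^v$, and
\[ \Z^{S\cup\{v\}}=K_0(\cW)\oplus\Z\,\underline{\dim}\,E^v\oplus K_0(\cU). \]
So $E^v$ has dimension one at $v$, and $\sigma(E^v)=-\pi_v$.

\begin{lemma}\label{lem:inequalities}
The cell of $(S,\cW,\cU)$ is defined by the following inequalities.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\sigma(E)\ge0$ when $E$ is a projective object of $\cU$ or an injective object of $\cW$.
\item $\sigma(E)\le0$ when $E\in\cU$ is a quotient of $N_\cU$, or $E\in\cW$ is a subobject of $Q^\cW$.
\item $\sigma(E^v)\le0$ for $v\notin S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inequalities (1) say that $\kappa\in\cone(\cU)$ and $\eta\in\cone(\cW)$, and (3) says that $\pi_v\ge0$. By duality, it remains to show for $\kappa\in\cone(\cU)$ that $\eu\cdot\kappa\le0$ on the quotients of $N$ if and only if the same holds on the quotients of $N_\cU$ in $\cU$.

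If $L$ is a quotient of $N$, then $L_\cU$ is a quotient of $N_\cU$, and $\eu L\kappa\le\eu{L_\cU}\kappa$ by Lemma \ref{lem:reflection}. Conversely, let $E\in\cU$ be a quotient of $N_\cU$, and let $L$ be the image of $N$ in $E$. Then $E/L$ is a quotient of an object of $\cW$, so it has no nonzero maps to $\cU$. Hence $\eu{E/L}\kappa\le0$ and $\eu E\kappa\le\eu L\kappa$.
\end{proof}

\begin{lemma}\label{lem:full}
In a full chart, $\Hom(N,P)=0$ for each projective object $P$ of $\cU$, and $\Hom(I,Q)=0$ for each injective object $I$ of $\cW$.
\end{lemma}
\begin{proof}
The image of a nonzero map $N_\cU\to P$ would be a nonzero projective quotient of $N_\cU$. By (1) and (2), every weight in the cell would vanish on it, contrary to fullness. The second claim is dual.
\end{proof}

Choose a weight $\rho$ whose coefficients are positive and linearly independent over $\mathbb Q$, and put
\[ \theta^t=\theta-t\rho\qquad(t>0). \]
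For each $t>0$, \emph{all integer vectors annihilated by $\theta^t$ are proportional}. To see this, suppose that $\theta^t(\delta)=\theta^t(\epsilon)=0$ with $\delta\neq0$. Then $\theta(\delta)=t\rho(\delta)\ne0$. The integer vector $\theta(\epsilon)\delta-\theta(\delta)\epsilon$ is annihilated by $\rho$, so it is zero.

\begin{lemma}\label{lem:finite}
Only finitely many full charts have a cell containing $\theta^t$ for some $t>0$.
\end{lemma}
\begin{proof}
Let $(S,\cW,\cU)$ be such a chart. Let $P$ be the direct sum of the indecomposable projectives of $\cR_S$, and put $B=P_\cU$. For $L\in\cU$, the dimension of $\Hom(B,L)$ is the total dimension of $L$. So $B$ is projective in $\cU$, and the number $e$ of its indecomposable summands is the sum of the total dimensions of the simple objects of $\cU$. Each summand $P'$ satisfies $\theta(P')>\theta^t(P')\ge0$. Since $\theta$ is integral, $e\le\theta(B)$.

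The cokernel of $P\to B$ is injective in $\cW$. Lemma \ref{lem:full} therefore shows that $\Hom(B,Q)$ embeds in $\Hom(P,Q)$, and also that $\Hom(N,B)=0$. Thus
\[ e\le\theta(B)\le\dim\Hom(B,Q)+\dim\Hom(N,B)\le\dim\Hom(P,Q)\le\sum_v\gamma_v. \]
The simple objects of $\cU$ are exceptional, they have bounded dimension, and they determine $\cU$. This leaves finitely many possibilities.
\end{proof}

\begin{proposition}\label{prop:crossing}
Assume that $N$ lies on no rational curve in $Z$. If $t>0$ and $\theta^t$ lies in the cell of a full chart, then the same is true of $\theta^{t'}$ for all $t'<t$ sufficiently close to $t$.
\end{proposition}
\begin{proof}
Let $\sigma=\theta^t$ lie in the cell of the full chart $(S,\cW,\cU)$. We may assume that $\theta^{t'}$ is outside this cell for $t'<t$. Decreasing $t$ preserves the inequalities (1) of Lemma \ref{lem:inequalities}, so a nontrivial inequality of type (2) or (3) is tight at $\sigma$. As $\sigma$ lies on only one rational hyperplane through the origin, it is in the relative interior of a facet $\Phi$.

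We will find an exceptional $E$ on which all weights in $\Phi$ vanish, and a chart whose cell contains $\Phi$ together with $\eu E\cdot$ or $\eu\cdot E$. This suffices. Since $\eu EE=1$, the new cell contains all weights near $\sigma$ that are nonnegative on $E$. So the new chart is full, and its cell contains $\theta^{t'}$.

\smallskip
\emph{Type \textup{(2)}.} By duality, assume that $\sigma$ vanishes on a nonzero quotient of $N_\cU$ in $\cU$. Let $\cS$ consist of those $L\in\cU$ such that $\sigma(L)=0$ and $\sigma\le0$ on all quotients of $L$ in $\cU$. These are the semistable objects in the sense of King \cite{King}, so $\cS$ is an abelian subcategory closed under extensions.

Let $L'$ be the image of a map $N_\cU\to L$ with $L\in\cS$. Then $\sigma(L')\le0$ by (2) and $\sigma(L/L')\le0$, so $\sigma(L')=0$. Using (2) again, $L'\in\cS$. It follows that $N_\cU$ has a largest quotient $N_\cS$ in $\cS$, and that $N\to N_\cS$ is a reflection. By assumption $N_\cS\ne0$. Let $E$ be a simple quotient of $N_\cS$ in $\cS$. Then $\End(E)=\C$. Also $\theta(E)=t\rho(E)>0$, so $\theta(E)\geq1$.

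Let $p\colon N\to E$ be the composite map. Its cokernel is a quotient of the cokernel of $N\to N_\cU$, so by Lemma \ref{lem:full} it has no nonzero maps to $Q$. Thus $ip\ne0$ for every nonzero $i\colon E\to Q$.

Suppose that $\Ext^1(E,E)\ne0$, so that $\eu EE\le0$. The dimension vectors of $N_\cS$ and $E$ are both annihilated by $\sigma$, so the first is $s$ times the second for some $s\ge1$. Lemma \ref{lem:reflection} gives
\[ \eu\beta E\le\eu{N_\cS}E=s\eu EE\le\eu EE. \]
Hence $\eu EE+\eu E\gamma\ge\theta(E)\ge1$. In particular $\eu E\gamma\geq1$ and $\Hom(E,Q)\ne0$. Lemma \ref{lem:curve} now gives a rational curve through $N$, a contradiction. So $E$ is exceptional, and Lemma \ref{lem:curve} then forces $\Hom(E,Q)=0$.

Consider the chart $(S,\cW',\cU')$ with $\cU'=\cU\cap E^\perp$. The category $\cW'$ contains $\cW$ and $E$. Since $\Hom(E,Q)=0$, the new cell contains $\eu E\cdot$. To show that it contains $\Phi$, take an integral weight in $\Phi$, with coordinates $\kappa,\eta,\pi$. We only need to check that $\kappa\in\cone(\cU')$. We have $\eu E\kappa=0$, and $\eu\cdot\kappa\le0$ on the quotients of $E$ in $\cU$ by (2). Since $E$ has an open orbit, Theorem \ref{thm:schofield}(a), applied within $\cU$, gives $K\in\cU$ of dimension $\kappa$ with $\Hom(E,K)=0$. Then $E\perp K$, so $K\in\cU'$, as required.

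\smallskip
\emph{Type \textup{(3)}.} Now $\Phi$ is the facet $\pi_v=0$. Put $E=E^v$ and $S'=S\cup\{v\}$. If $\Hom(E,Q)=0$, then the cell of $(S',{}^\perp\cU\cap\cR_{S'},\cU)$ contains $\Phi$ and $\eu E\cdot$. If $\Hom(N,E)=0$, then the cell of $(S',\cW,\cW^\perp\cap\cR_{S'})$ contains $\Phi$ and $\eu\cdot E$. We show that one of these two cases occurs.

Let $L\subseteq E$ be supported on $S$. Because $\cW\perp E\perp\cU$, we have $\Hom(\cW,L)=0$ and $\Ext^1(L,\cU)=0$. By Theorem \ref{thm:perp}(c), the first equation makes $L\to L_\cU$ injective. By Lemma \ref{lem:reflection}, the second makes $L_\cU$ projective in $\cU$. Lemma \ref{lem:full} gives $\Hom(N,L)=0$. Thus every nonzero $p\colon N\to E$ is nonzero at the vertex $v$. Dually, so is every nonzero $i\colon E\to Q$. Since $E$ has dimension one at $v$, any such $p$ and $i$ satisfy $ip\ne0$. If $\Hom(N,E)$ and $\Hom(E,Q)$ were both nonzero, Lemma \ref{lem:curve} would give a rational curve through $N$.
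\end{proof}

\section{A Nonvanishing Theorem for Quiver Grassmannians}\label{sec:nonvanishing}

We can now prove Theorem \ref{thm:quiver}, which we restate in the notation of Section \ref{sec:forms}. We then derive the twisted form needed for Grothendieck polynomials.

\begin{namedtheorem}[\ref{thm:quiver}]
The following are equivalent: \textup{(a)} $H^0(Z,\omega_Z)\ne0$; \textup{(b)} some point of $Z$ lies on no rational curve; \textup{(c)} $\theta\le0$ on $\Quot(\beta)\cap\Sub(\gamma)$.
\end{namedtheorem}
\begin{proof}
If (c) holds, then a positive multiple of $\theta$ has an integral splitting. By Proposition \ref{prop:sections}, a positive power of $\omega_Z$ has a nonzero section. The same is true if (a) holds. A component of $Z$ on which this section is nonzero is not uniruled, so its general point lies on no rational curve \cite[Section IV.1]{Kol}. Thus each of (a) and (c) implies (b).

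Assume (b), and use such a point $N$ in Section \ref{sec:charts}. Let $\Theta$ be the set of $t>0$ for which $\theta^t$ lies in the cell of a full chart. By Example \ref{ex:start}, it contains all large $t$. Put $t_0=\inf\Theta$. Cells are closed, and by Lemma \ref{lem:finite} only finitely many are involved, so $\theta-t_0\rho$ lies in the cell of a full chart. Proposition \ref{prop:crossing} forces $t_0=0$. Therefore $\theta$ lies in a cell and has an integral splitting. This gives (c), and Proposition \ref{prop:sections} gives (a).
\end{proof}

\begin{corollary}\label{cor:twist}
Fix a vertex $c$ and write $\cO(1)=\det\cN_c^*$. Then $H^0(Z,\omega_Z(1))\ne0$ if and only if $\theta(\delta)\le\delta_c$ for all $\delta\in\Quot(\beta)\cap\Sub(\gamma)$.
\end{corollary}
\begin{proof}
Put $n=\beta_c$. Enlarge $\Gamma$ by two vertices $u,z$, one arrow $c\to z$ and two arrows $u\to z$. Extend $\beta,\gamma$ to $\beta^+,\gamma^+$ by
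\[ \beta^+_u=\gamma^+_u=\gamma^+_z=1,\qquad\beta^+_z=n+1. \]
Let $Z^+$ be the quiver Grassmannian of a general extension of $M$ to the new quiver. By \eqref{eq:theta}, the weight $\theta^+$ has coefficient zero at $u$ and $z$, and on the old vertices it is $\theta(\delta)-\delta_c$. So $\omega_{Z^+}$ is the pullback of $\omega_Z(1)$.

On $Z\times\mathbb P^1$, the new arrows define a map $\cN_c\oplus\cO_{\mathbb P^1}(-1)^{\oplus2}\to\cO^{\oplus(n+2)}$, which is a general section of a globally generated bundle. Its determinant cuts out a reduced divisor $D$ of class $\cO(1)\boxtimes\cO(2)$, and $D$ surjects onto $Z$. The variety $Z^+$ parametrizes the hyperplanes containing the image of this map, so it is the standard resolution of $D$. A nonzero section of $\omega_Z(1)$ therefore pulls back to a nonzero section of $\omega_{Z^+}$. Conversely, $H^0(\omega_{Z^+})$ embeds in $H^0(\omega_D)$, and the adjunction sequence of $D$ gives an exact sequence
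\[ H^0(Z,\omega_Z(1))\longrightarrow H^0(D,\omega_D)\longrightarrow H^1(Z\times\mathbb P^1,\omega_{Z\times\mathbb P^1})=H^0(Z,\omega_Z). \]
If the first group vanishes, so does the last, since $\cO(1)$ is globally generated. Thus $H^0(\omega_Z(1))\ne0$ if and only if $H^0(\omega_{Z^+})\ne0$.

By Theorem \ref{thm:quiver}, it remains to show that forgetting $u$ and $z$ maps $\Quot(\beta^+)\cap\Sub(\gamma^+)$ onto $\Quot(\beta)\cap\Sub(\gamma)$. It clearly maps into this cone. Let $e_u,e_z$ be the new unit vectors and $\epsilon=e_u+e_z$. Take general representations $N^+,Q^+$ of dimensions $\beta^+,\gamma^+$, with restrictions $N,Q$ to $\Gamma$.

If $N/N'$ has dimension $\delta$, then the quotient of $N^+$ by the subrepresentation generated by $N'$ has dimension $\delta+\delta_ce_z+\epsilon$. In particular $\epsilon\in\Quot(\beta^+)$. A subrepresentation of $Q$ of dimension $\delta$ generates one of $Q^+$ of dimension $\delta+se_z$ with $s\le\delta_c$, and both $e_z$ and $\epsilon$ lie in $\Sub(\gamma^+)$. Hence for any $\delta\in\Quot(\beta)\cap\Sub(\gamma)$, the vector $\delta+\delta_ce_z+\ell\epsilon$ lies in $\Quot(\beta^+)\cap\Sub(\gamma^+)$ once $\ell$ is large.
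\end{proof}

\section{Application to the Support of Products of Grothendieck Polynomials}\label{sec:application}

We now specialize to a star-shaped quiver. Keep the notation of Theorem \ref{thm:main} and put $m=n+q$. Let $\Gamma$ have $r$ arms
\[ (k,1)\to(k,2)\to\dots\to(k,m)\qquad(k\in[r]), \]
whose last vertices are all identified with one central vertex $c$. Put $i^k_a=q+a-\lambda^k_a$ for $a\in[n]$, and list the other elements of $[m]$ as $j^k_1>\dots>j^k_q$. Exactly $\lambda^k_a$ of them exceed $i^k_a$, so
\begin{equation}\label{eq:outside}
j^k_b<i^k_a\iff b>\lambda^k_a.
\end{equation}
Define $\beta_{kl}=\#\{a\mid i^k_a\le l\}$ and $\gamma_{kl}=l-\beta_{kl}$. A general $M$ of dimension $\beta+\gamma$ is a tuple of $r$ general flags in $\C^m$. Let $Z=\Gr_\beta(M)$, which may now be empty. The second half of the next lemma is Brion's argument \cite{Brion} in this setting.

\begin{lemma}\label{lem:brion}
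Condition \textup{(i)} of Theorem \ref{thm:main} holds if and only if $Z\ne\emptyset$, that is, if and only if the cohomology classes of $\lambda^1,\dots,\lambda^r$ have nonzero product. The coefficient of $G_\nu$ in $G_{\lambda^1}\cdots G_{\lambda^{r-1}}$ is $\pm\dim H^0(Z,\omega_Z(1))$.
\end{lemma}
\begin{proof}
For $\delta\in\R^{\Gamma_0}$, write $d_{kl}=\delta_{kl}-\delta_{k,l-1}$, where $l\in[m]$ and $\delta_{k0}=0$. Summation by parts gives
\begin{equation}\label{eq:parts}
\eu\delta\gamma=q\delta_c-\sum_{k,l}(q-\gamma_{kl})d_{kl},\qquad
\eu\beta\delta=n\delta_c-\sum_{k,l}\beta_{k,l-1}d_{kl}.
\end{equation}
A general $N$ of dimension $\beta$ consists of $r$ general flags in $\C^n$, the $k$th of which jumps at the positions $i^k_a$. A subrepresentation with central space $T$ is a choice of nested subspaces of the $T\cap N_{kl}$. Its jumps along arm $k$ are obtained by moving each $i^k_a$ with $a\in\pos_k(T)$ weakly toward $m$. So for any real numbers $\xi_{kl}$, the maximum of $\sum\xi_{kl}d_{kl}$ over these subrepresentations is
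\begin{equation}\label{eq:max}
\sum_k\sum_{a\in\pos_k(T)}\ \max_{l\ge i^k_a}\xi_{kl}.
\end{equation}
For $\xi_{kl}=q-\gamma_{kl}$, the inner maximum is $\lambda^k_a$. Theorems \ref{thm:schofield}(b) and \ref{thm:ff} now show that $Z\ne\emptyset$ is equivalent to (i).

The subrepresentations along arm $k$ alone are the flags $V_1\subset\dots\subset V_n$ with $\dim V_a=a$ and $V_a\subseteq M_{k,i^k_a}$. They form the Kempf--Laksov resolution of the Schubert variety of $\lambda^k$, and $Z$ is the fiber product of these $r$ resolutions over $\Gr(n,m)$. By Kleiman's theorem, the fiber product is transverse, and each component of $Z$ maps birationally to its image. Schubert varieties have rational singularities, so $[\cO_Z]$ pushes forward to $\prod_k\cO_{\lambda^k}$. By Theorem \ref{thm:buch}, the coefficient is $\chi(Z,\cO(-1))$. Since $\cO(1)$ is nef and big on each component, Kawamata--Viehweg vanishing and Serre duality finish the proof.
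\end{proof}

\begin{namedtheorem}[\ref{thm:main}]
$G_\nu$ occurs in $G_{\lambda^1}\cdots G_{\lambda^{r-1}}$ if and only if conditions \textup{(i)} and \textup{(ii)} hold.
\end{namedtheorem}
\begin{proof}
By Lemma \ref{lem:brion} and Corollary \ref{cor:twist}, we must show that (ii) holds if and only if the weight $\delta_c-\theta(\delta)$ is a sum $\sigma'+\sigma''$ with $\sigma'\ge0$ on $\Quot(\beta)$ and $\sigma''\ge0$ on $\Sub(\gamma)$. By \eqref{eq:parts},
\[ \delta_c-\theta(\delta)=\sum_{k,l}\tau_{kl}d_{kl}-(m-1)\delta_c,\qquad\text{where }\tau_{kl}=\beta_{k,l-1}+q-\gamma_{kl}. \]
At $l=i^k_a$ we have $\tau_{kl}=a-1+\lambda^k_a$. The forms $d_{kl}$ span all weights, so every decomposition can be written as
\[ \sigma'=\sum_{k,l}\xi_{kl}d_{kl}-(m-1)\delta_c,\qquad\sigma''=\sum_{k,l}(\tau_{kl}-\xi_{kl})d_{kl} \]
for some real numbers $\xi_{kl}$. Given these, define weakly decreasing sequences
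\begin{equation}\label{eq:xy}
x^k_a=\max_{l\ge i^k_a}\xi_{kl},\qquad y^k_b=\min_{l\ge j^k_b}(\tau_{kl}-\xi_{kl}).
\end{equation}

By \eqref{eq:max}, $\sigma'\ge0$ on $\Quot(\beta)$ if and only if
\[ \sum_k\Big(\sum_{a\in[n]}\xi_{k,i^k_a}-\sum_{a\in\pos_k(T)}x^k_a\Big)\ge(m-1)(n-\dim T)\quad\text{for all }T\subseteq\C^n. \]
The case $T=\C^n$ says that $\xi_{k,i^k_a}=x^k_a$ for all $k$ and $a$. Given this, the other cases say, by \eqref{eq:ffquot}, that the $x^k$ are the spectra of matrices with $\sum X_k\succeq m-1$.

In a general representation of dimension $\gamma$, the $e$th jump of arm $k$ is at $j^k_{q+1-e}$. The argument for \eqref{eq:max} shows that $\sigma''\ge0$ on $\Sub(\gamma)$ if and only if
\[ \sum_k\sum_{e\in\pos_k(T)}y^k_{q+1-e}\ge0\quad\text{for all }T\subseteq\C^q. \]
By \eqref{eq:ffsub} applied to $-Y_k$, this says that the $y^k$ are the spectra of matrices with $\sum Y_k\succeq0$.

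Suppose that a decomposition exists. If $b>\lambda^k_a$, then \eqref{eq:outside} lets us take $l=i^k_a$ in the definition of $y^k_b$. This gives $x^k_a+y^k_b\le a-1+\lambda^k_a\le a+b-2$, so (ii) holds.

Conversely, take spectra $x^k,y^k$ as in (ii). Set $\xi_{k,i^k_a}=x^k_a$, and let the other $\xi_{kl}$ be very negative. Then the first formula in \eqref{eq:xy} returns $x^k$. If $i^k_a>j^k_b$, then $b>\lambda^k_a$, and the inequality for the box $(a,\lambda^k_a+1)$ gives
\[ \tau_{k,i^k_a}-\xi_{k,i^k_a}=a-1+\lambda^k_a-x^k_a\ge y^k_{\lambda^k_a+1}\ge y^k_b. \]
So the second formula in \eqref{eq:xy} returns numbers no smaller than $y^k_b$. Hence $\sigma'\ge0$ on $\Quot(\beta)$ and $\sigma''\ge0$ on $\Sub(\gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) By \cite{Kly,KT}, the triples of spectra of $n\times n$ Hermitian matrices $A,B,A+B$ are the boundary values of real hives. Hives are defined by $O(n^2)$ linear inequalities with coefficients $0,\pm1$. Introduce the spectra of the partial sums of the $A_k$, the $X_k$ and the $Y_k$ as extra variables. Conditions (i) and (ii) then become linear programs with $O(rm^2)$ variables and constraints, whose data are integers of absolute value at most $m$.

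(b) Use a rectangle containing $\nu''$. Condition (i) is preserved when $\lambda^r$ shrinks, so it passes from $\nu'$ to $\nu$. Condition (ii) is preserved when $\lambda^r$ grows, so it passes from $\nu''$ to $\nu$.

(c) Replacing $A_k$ by $tA_k\otimes I_t$ in (i) shows that a nonzero product of Schubert cohomology classes stays nonzero under $\lambda\mapsto\lambda^{[t]}$. On position sets, this operation replaces $a$ by $\{t(a-1)+1,\dots,ta\}$. Theorem \ref{thm:ff} therefore has the following consequence. If $tn\times tn$ Hermitian matrices have sum $\preceq s$, or $\succeq s$, then the averages of their eigenvalues over consecutive blocks of length $t$ are the spectra of $n\times n$ matrices with the same property.

Apply this to the matrices given by Theorem \ref{thm:main} for the enlarged partitions, and divide by $t$. We obtain (i), together with matrices satisfying $\sum X_k\succeq(tm-1)/t\ge m-1$ and $\sum Y_k\succeq0$. If $(a,b)$ is outside $\lambda^k$, then $(t(a-1)+1,\,t(b-1)+1)$ is outside $(\lambda^k)^{[t]}$. The average of a block is at most its first entry, so the new eigenvalues satisfy $x^k_a+y^k_b\le a+b-2$. Thus (ii) holds.
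\end{proof}

\begin{example}
Take $n=q=2$ and $\lambda^1=\lambda^2=(1)$. For $\nu=(2,1)$ we have $\lambda^3=(1)$, and $X_k=I$, $Y_k=0$ satisfy (ii). For $\nu=(2,2)$ we have $\lambda^3=\emptyset$. The boxes $(1,2)$ and $(2,1)$ give $\operatorname{tr}X_k+\operatorname{tr}Y_k\le2$ for $k=1,2$, and the box $(1,1)$ gives $\operatorname{tr}X_3+\operatorname{tr}Y_3\le0$. Condition (ii) needs total trace at least $6$, so it fails. This agrees with $G_1^2=G_2+G_{11}-G_{21}$.
\end{example}

\begin{example}\label{ex:stretch}
Let
\[ \lambda=\mu=(3,3,2,2,1,1),\qquad\nu=(4,4,4,4,4,3,3,2,2,1,1). \]
We claim that $c_{\lambda\mu}^\nu=0$ and $c_{2\lambda,2\mu}^{2\nu}\ne0$.

For the first claim take $n=11$ and $q=4$, so that $\lambda^1=\lambda^2=\lambda^3=\lambda$. Suppose that (ii) holds. Add the inequalities for the boxes $(7,1),(5,2),(3,3),(1,4)$ over all $k$. Since $\operatorname{tr}\sum Y_k\ge0$,
\[ \sum_{k=1}^3(x^k_1+x^k_3+x^k_5+x^k_7)\le54. \]
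Weyl's inequalities and $\sum X_k\succeq14$ give $x^1_a+x^2_b+x^3_e\ge14$ whenever $a+b+e\le13$. The triples $(7,3,3)$, $(5,7,1)$, $(3,1,7)$ and $(1,5,5)$ then show that the same sum is at least $56$, a contradiction.

For the second claim take $n=11$ and $q=8$, so that all three partitions are $(6,6,4,4,2,2)$. Every box outside this partition has $a+b-2\ge6$, so $X_k=6I$ and $Y_k=0$ satisfy (ii). For (i), use diagonal matrices. Fill the eleven diagonal positions of $(A_1,A_2,A_3)$ with each cyclic shift of $(6,2,0)$ twice, each cyclic shift of $(4,4,0)$ once, and $(0,0,0)$ twice.
\end{example}

\section{Arbitrary Permutations}\label{sec:flags}

Our results do not decide which $\mathfrak G_w$ occur in $\mathfrak G_u\mathfrak G_v$ for arbitrary permutations. For the terms of lowest degree, Pak and Robichaux \cite{PR} give a randomized polynomial time test. In every degree, Brion's theorem \cite{Brion} identifies the coefficient, up to sign, with the dimension of a space of top forms on a general triple intersection of Schubert varieties, with poles allowed along the boundary of the third.

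These intersections are resolved by varieties of \emph{flags} of subrepresentations. Flags are governed by an algebra of global dimension two, whereas Section \ref{sec:charts} uses the vanishing of $\Ext^2$ throughout. Is a flag variety of a general quiver representation also either uniruled or of positive geometric genus? Can the vanishing of all structure constants of Grothendieck polynomials be decided in polynomial time?

\end{document}
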